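# Warped products and the curvature-dimension condition without non-branching assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ketterer's conjecture that a warped product with an Alexandrov base and an arbitrary CD fiber satisfies the sharp curvature-dimension condition. The same argument shows that CD\*(K,N) and CD(K,N) are equivalent on every metric measure space when N ≥ 2. We also prove that the CD condition with finite dimension parameters passes to products. No non-branching or Hilbertian hypothesis is needed.

## 1. Results

The $N$-warped product $B\times_f^N F$ is $B\times F$ with the length element $(|\dot\alpha|^2+f(\alpha)^2|\dot\beta|^2)^{1/2}$ and the measure $f^N\mathcal H^d\otimes m_F$, where $d=\dim B$. Points at distance zero are identified.

**Theorem A.** Let $B$ be a complete Alexandrov space of dimension $1\le d<\infty$ and curvature $\ge K$. Let $f:B\to[0,\infty)$ be locally Lipschitz, not identically zero, and zero on $\partial B$, with $f''+Kf\le0$ along unit-speed geodesics. Let $\kappa\in\mathbb R$ satisfy:

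- $\kappa\ge Kf^2$ on $B$, if $\partial B=\emptyset$;
- $\kappa\ge0$ and $|\nabla f|\le\sqrt\kappa$ on $\partial B$, if $\partial B\ne\emptyset$.

Let $F$ be any $\mathrm{CD}((N-1)\kappa,N)$ space, $1\le N<\infty$. If $N=1$ and $\kappa>0$, assume $\operatorname{diam}F\le\pi/\sqrt\kappa$. Then $B\times_f^NF$ satisfies $\mathrm{CD}((N+d-1)K,N+d)$.

This is the conjecture in [K1, §3], with the standing hypotheses of that paper written out. In particular, the Euclidean cone over a $\mathrm{CD}(N-1,N)$ space of diameter at most $\pi$ is $\mathrm{CD}(0,N+1)$. That is the direct implication in Bacher and Sturm's Conjecture 2.2 in [BS2].

**Theorem B.** Let $2\le N<\infty$. Every $\mathrm{CD}^*(K,N)$ space and every $\mathrm{CD}^e(K,N)$ space satisfies $\mathrm{CD}(K,N)$. In particular, $\mathrm{CD}^*(K,N)$ and $\mathrm{CD}(K,N)$ are equivalent.

**Theorem C.** Let $1\le N_1,N_2<\infty$. The $\ell^2$-product of a $\mathrm{CD}(K,N_1)$ space and a $\mathrm{CD}(K,N_2)$ space satisfies $\mathrm{CD}(K,N_1+N_2)$.

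**Previous results.** Theorem A was known in three cases, all due to Ketterer:

- a base with smooth interior, smooth $f$, and a Finsler fiber [K1], extending [BS2];
- cones over RCD spaces [K2];
- a one-dimensional base and a compact RCD fiber [K3].

For a one-dimensional base, smooth $f$, and an essentially non-branching CD fiber, Calisti, Ketterer and Sämann [CKS] obtained the weaker measure contraction property and conjectured CD.

For essentially non-branching spaces, Theorem B is due to Cavalletti and Milman [CM], with [EKS] for $\mathrm{CD}^e$ and [Li] for infinite measure. Theorem C was known for non-branching spaces [BS1, DS] and for RCD spaces [AGS, EKS, CM].

We do not treat the converse implication of [BS2], or Theorem B for $N<2$. Theorem B concerns global conditions. The spatial local-to-global property fails for branching spaces [R2].

**Method.** Lemma 1 turns volume estimates into density bounds by rerouting a transport. It replaces the usual appeal to non-branching. We then split a transport into a fiber motion, of dimension $N-1$, and a motion in $B\times_f\mathbb R$, of dimension $d+1$. An entropy inequality, Lemma 2, shows that their interaction has the favorable sign. When $B$ is a point, this is the splitting into orthogonal and tangential distortion that underlies [CM].

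## 2. Conventions

A *space* $(X,\mathsf d,m)$ is a proper geodesic space with more than one point and a Radon measure of full support. For complete separable spaces, properness and the existence of geodesics follow from each curvature-dimension condition below. Geodesics are minimizing, and $L$ denotes their length. We use standard measurable selection, gluing and Kantorovich duality [V].

Let $\operatorname{sn}_k$ solve $u''+ku=0$, $u(0)=0$, $u'(0)=1$, and let $\pi_k\in(0,\infty]$ be its first positive zero. Put
$$\sigma_k^t(L)=\frac{\operatorname{sn}_k(tL)}{\operatorname{sn}_kL},\qquad \tau^t_{K,N}=t^{1/N}\big(\sigma^t_{K/(N-1)}\big)^{1-1/N},$$
with $\sigma_k^t(0)=t$ and $\sigma_k^t(L)=\infty$ for $L\ge\pi_k$. For $N=1$ we consider only $K\le0$, and $\tau^t=t$.

The condition $\mathrm{CD}(K,N)$ of [S] requires, for all $\mu_i=\rho_im$ with finite second moments, an optimal coupling $(x_0,x_1)$ and a $W_2$-geodesic $\mu_t=\rho_tm$ such that
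$$\int\rho_t^{1-1/N'}dm\ge \mathbb E\Big[\tau^{1-t}_{K,N'}(L)\rho_0(x_0)^{-1/N'}+\tau^{t}_{K,N'}(L)\rho_1(x_1)^{-1/N'}\Big]\tag{1}$$
for all $t\in(0,1)$ and $N'\ge N$, where $L=\mathsf d(x_0,x_1)$.

The reduced condition $\mathrm{CD}^*$ [BS1] uses $\sigma_{K/N'}$ in place of $\tau_{K,N'}$, for boundedly supported measures. The entropic condition $\mathrm{CD}^e$ [EKS] requires $U(\mu_t)\ge\sigma_{K/N}^{1-t}(W_2)U(\mu_0)+\sigma_{K/N}^{t}(W_2)U(\mu_1)$ along some geodesic. Here $U=e^{-\mathrm{Ent}/N}$ and $\mathrm{Ent}=\int\rho\log\rho\,dm$.

Convexity of $k\mapsto\log\sigma_k^t(1)$ gives
$$\sigma^t_{K/N_1}(L_1)^{N_1}\,\sigma^t_{K/N_2}(L_2)^{N_2}\ge\sigma^t_{K/(N_1+N_2)}\Big(\sqrt{L_1^2+L_2^2}\Big)^{N_1+N_2}.\tag{2}$$
In particular, $\tau_{K,N}\ge\sigma_{K/N}$.

**Means.** Put $u\oplus_\nu v=(u^{1/\nu}+v^{1/\nu})^\nu$ and $u\oplus_0v=\max(u,v)$. This mean is concave for $\nu\ge1$. Hölder's inequality gives
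$$(u\oplus_\nu v)(u'\oplus_{\nu'}v')\ge uu'\oplus_{\nu+\nu'}vv'.\tag{3}$$
For fixed $q\in(0,1)$, put $u\odot_\nu v=(u/q^\nu)^q(v/(1-q)^\nu)^{1-q}$. This mean is always concave, and it satisfies (3) with equality. Moreover $u\odot_\nu v\le u\oplus_\nu v$, and for $u,v>0$ the supremum over $q$ equals $u\oplus_\nu v$.

**Density bounds.** For a random point $z$ and a random weight $w\ge0$, let $[w;z]$ be the measure $A\mapsto\mathbb E[w1_A(z)]$. The inequality $[w;z]\le m$ says that $\mathbb E[w\mid z]$ is at most $1/\rho(z)$ on the absolutely continuous part $\rho m$ of the law of $z$, and is zero on the singular part. It passes to weak limits with uniformly bounded weights.

**Calibrated families.** For a compact family $G$ of curves, let $G_t$ be the set of their positions at time $t$. The function $t\mapsto m(G_t)$ is upper semicontinuous.

Let $\phi_i$ be continuous on compact sets $A_i$, with $\phi_1(y)-\phi_0(x)\le\mathsf d(x,y)^2/2$. The associated *calibrated family* consists of all geodesics $[0,1]\to X$ from $A_0$ to $A_1$ whose endpoints give equality. Every compactly supported optimal plan lives on such a family. Two members that meet at an interior time have equal length, and switching from one to the other there gives another member.

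**Definition.** A space satisfies $\mathrm{BM}(K,N)$ if the following holds for all $t\in(0,1)$ and $V_0,V_1>0$. Whenever a calibrated family $G$ has a random member $\gamma$ with $[V_i;\gamma_i]\le m$ for $i=0,1$,
$$m(G_t)\ge V_0\inf_G\sigma^{1-t}_{K/N}(L)^N\ \oplus_N\ V_1\inf_G\sigma^t_{K/N}(L)^N.\tag{4}$$

This is a variant of the strong Brunn–Minkowski inequality of [MPR]. Each of CD, $\mathrm{CD}^*$ and $\mathrm{CD}^e$ implies BM. Indeed, every optimal plan between the two endpoint laws lives on $G$, so Jensen's inequality gives (4).

## 3. Two lemmas on couplings

A *network* is a compact set $R\subset X_0\times X\times X_1$ closed under switching:
$$(x,z,y),(x',z,y')\in R\ \Longrightarrow\ (x,z,y')\in R.$$
The three factors carry Radon measures $m_0,m,m_1$. Let $Z(A_0,A_1)$ be the set of middle points of triples in $R$ with ends in $A_0$ and $A_1$.

Let $M:[0,\infty)^2\to[0,\infty)$ be continuous and 1-homogeneous. We say that $R$ *expands by $M$* if
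$$m(Z(A_0,A_1))\ge M(V_0,V_1)$$
whenever the $A_i$ are compact, $V_i\ge0$, and some random triple in $R\cap(A_0\times X\times A_1)$ satisfies $[V_0;x]\le m_0$ and $[V_1;y]\le m_1$.

**Fubini principle.** Suppose a network consists of triples $((p,x),(p,z),(p,y))$, with $p\in(Y,m_Y)$, and each $p$-section expands by $M$. Then the whole network expands by $M$ for the product measures. Indeed, unless $V_0=V_1=0$, the law of $p$ has a density $h$. Conditioning on $p$ replaces $V_i$ by $h(p)V_i$, and we integrate the resulting bound $h(p)M(V_0,V_1)$.

**Lemma 1 (rerouting).** Let $R$ expand by a concave $M$. Let $(x,z,y)\in R$ be random, with bounded weights satisfying $[w_0;x]\le m_0$ and $[w_1;y]\le m_1$. Then there is another weighted random triple in $R$, with the same laws of $(x,w_0)$ and $(y,w_1)$, such that
$$[M(w_0,w_1);z]\le m.$$

The case of constant weights is close to Rajala's density bounds [R1]. The layers in Step 1 are modeled on Fujishige's lexicographically optimal bases [Fu].

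*Proof.* We may take the three factors compact.

*Step 1.* We show that every weighted triple as in the hypothesis satisfies, for compact $A_i$,
$$\mathbb E\big[M(w_0,w_1)1_{A_0}(x)1_{A_1}(y)\big]\le m(Z(A_0,A_1)).\tag{5}$$

Let $R'=R\cap(A_0\times X\times A_1)$. Consider finite measures $Q$ on $R'\times[0,1]$, with last coordinate $s$, such that the $x$-marginal of $(1-s)Q$ is at most $m_0$ and the $y$-marginal of $sQ$ is at most $m_1$. They form a compact set with bounded total mass. By homogeneity, it suffices to show $\int M(1-s,s)\,dQ\le m(Z(A_0,A_1))$ for these $Q$.

Approximate $M(1-s,s)$ uniformly by a smooth function with negative second derivative, and let $\tilde M$ be its homogeneous extension. It suffices to prove the bound for a maximizer $Q$ of $\int\tilde M(1-s,s)\,dQ$. Along $(1-s,s)$, the partial derivative $\partial_0\tilde M$ strictly increases with $s$, and $\partial_1\tilde M$ strictly decreases.

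Fix $s_*\in(0,1)$. Let $Q^-$ and $Q^+$ be the restrictions of $Q$ to $s<s_*$ and $s\ge s_*$. We claim that no nonzero measure $S$ on $R'$ has marginals $S_x=h_0Q^-_x$ and $S_y=h_1Q^+_y$ with $h_i\le1$.

Otherwise, for small $\eta>0$, decrease the first weight on $Q^-$ by $\eta(1-s_*)h_0(x)$ and the second weight on $Q^+$ by $\eta s_*h_1(y)$. Add $\eta S$ with weights $(1-s_*,s_*)$. This preserves the constraints. The derivative of the objective at $\eta=0$ is strictly larger than
$$|S|\,\big(\tilde M-(1-s_*)\partial_0\tilde M-s_*\partial_1\tilde M\big)(1-s_*,s_*),$$
which is zero by Euler's identity. This contradicts maximality and proves the claim.

We now use Kellerer's theorem [Kel]: a Borel set that is null for every coupling of two probability measures lies in $(E_0\times X_1)\cup(X_0\times E_1)$ for some null sets $E_i$. Thus, after removing a $Q_x^-$-null set and a $Q_y^+$-null set, no remaining $x$ and $y$ are joined in $R'$.

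Apply this for $s_*=1/k,\dots,(k-1)/k$. These values cut $Q$ into layers $Q^1,\dots,Q^k$. Choose compact sets $A_0^i\subset A_0$ and $A_1^i\subset A_1$ that avoid the relevant null sets and carry all but an arbitrarily small part of $Q^i$. Let $q_i$ be the mass they carry.

For $i<j$, no triple joins $A_0^i$ to $A_1^j$. By switching, the sets $Z(A_0^i,A_1^i)$ are disjoint. Expansion therefore gives
$$m(Z(A_0,A_1))\ge\sum_i q_i\,M\Big(1-\frac ik,\frac{i-1}k\Big).$$
Letting $k\to\infty$ proves (5).

*Step 2.* Let $h>0$ be continuous on $X$. Among weighted triples with the prescribed end laws, choose one minimizing $\mathbb E\log h(z)$. Apply Kantorovich duality to the lower semicontinuous cost $\min\{\log h(z):(x,z,y)\in R\}$. It gives continuous $a_k,b_k>0$ with $a_k(x)b_k(y)\le h(z)$ on $R$ and $a_k(x)b_k(y)\to h(z)$ in probability. By (5),
$$\mathbb E[a_k(x)b_k(y)M(w_0,w_1)]\le\int_0^\infty\!\!\int_0^\infty m\big(Z(\{a_k\ge u\},\{b_k\ge v\})\big)\,du\,dv\le\int h\,dm.$$
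For the last inequality, switching shows that the pairs $(u,v)$ counting a given $z$ form a rectangle of area at most $h(z)$. Fatou's lemma now gives $\mathbb E[h(z)M(w_0,w_1)]\le\int h\,dm$.

The attainable measures $[M(w_0,w_1);z]$ form a compact convex set. If none were at most $m$, Hahn–Banach separation would give a continuous $h\ge0$ violating the last inequality for all of them, with a positive gap. Adding a small constant to $h$ gives a contradiction. ∎

Our networks will consist of three positions along a family of curves. When we *reroute* a random curve, we reattach its initial and final parts, with any data they carry, using their old conditional laws given $(x,w_0)$ and $(y,w_1)$. By homogeneity, Lemma 1 can also be applied on any event of positive probability.

**Lemma 2 (exchange inequality).** Let $(x_0,y_0)$ and $(x_1,y_1)$ be compactly supported random points of $X\times Y$, of finite entropy relative to a product of Radon measures. There is a joint law of the four variables that preserves the laws of
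$$(x_0,y_0),\quad(x_1,y_1),\quad(x_0,x_1),\quad(y_0,y_1)$$
and satisfies
$$\mathrm{Ent}(x_0,y_1)+\mathrm{Ent}(x_1,y_0)\le\mathrm{Ent}(x_0,y_0)+\mathrm{Ent}(x_1,y_1).$$

*Proof.* The entropies of the single variables are finite and cancel. So the claim is the same inequality for mutual information.

First suppose the variables take finitely many values. Choose the joint law with the four prescribed marginals whose Shannon entropy $H_*$ is maximal. Then $x_1$ and $y_0$ are independent given $(x_0,y_1)$. Otherwise, resampling them conditionally independently would preserve the four marginals and increase the entropy. (This is the copying device of [ZY].) Likewise, $x_0$ and $y_1$ are independent given $(x_1,y_0)$.

Hence the sum of the Shannon entropies of the four triples equals
$$2H_*+H(x_0,y_1)+H(x_1,y_0).$$
By submodularity, the same sum is at least $2H_*+H(x_0,y_0)+H(x_1,y_1)$. This is the required inequality.

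In general, quantize each variable on finer and finer partitions and take a weak limit. Quantization does not increase the mutual informations on the right. Those on the left are lower semicontinuous. ∎

## 4. Fronts in the fiber

In this section $(F,\mathsf d,m)$ satisfies $\mathrm{BM}(K_0,N)$, and $\nu=N-1$.

**Lemma 3.** Define $G$ like a calibrated family, but with $\mathsf d^2/2$ replaced by $g(\mathsf d)$, where $g$ is convex and nondecreasing. Then
$$m(G_t)\ge m(G_0)\inf_G\sigma^{1-t}_{K_0/N}(L)^N.$$
In particular, (4) also holds when $V_0V_1=0$, and spheres of positive radius are null.

*Proof.* For geodesics from a compact set to a single point, apply (4) to an optimal transport onto a small ball and shrink the ball.

For general $G$ we discretize the target, as in [CH]. Take a finite $\eta$-net $\{y_i\}$ of $A_1$. Choose $b_i$ within $\eta$ of $\phi_1(y_i)$ so that the numbers $g(\mathsf d(x,y_i))-b_i$ are distinct for almost every $x\in G_0$. This excludes only countably many values of each $b_i-b_j$. Join $x$ to the strict minimizer $y_i$.

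Suppose a geodesic from $x$ to $y_i$ and one from $x'$ to $y_j$, of lengths $l$ and $l'$, meet at time $t$. Then
$$\mathsf d(x,y_j)\le tl+(1-t)l',\qquad\mathsf d(x',y_i)\le tl'+(1-t)l.$$
If $i\ne j$, convexity of $g$ contradicts strict minimality. So the estimates for the different targets add. As $\eta\to0$, all the geodesics used lie in any given neighborhood of $G$, and the inequality follows.

A sphere of positive measure would now give uncountably many disjoint concentric spheres of positive measure, which is impossible. ∎

**Fronts.** Let $r>0$, and let $a_i$ be continuous on compact sets $A_i\subset F$. Suppose that, for some $\Lambda$,
$$a_1(y)-a_0(x)\le\Lambda(\mathsf d(x,y)-r)_+,\qquad\text{strictly if }\mathsf d(x,y)\ne r.$$
The associated *front* $\mathcal F$ consists of all unit-speed geodesics $\beta:[0,r]\to F$ from $A_0$ to $A_1$ with $a_0(\beta_0)=a_1(\beta_r)$. This common value is the *level* $a(\beta)$.

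The triangle inequality gives two facts:

- Members that meet at the same time have the same level.
- Members of the same level satisfy $\mathsf d(\beta'_{s'},\beta_s)\ge s-s'$. If equality holds, following $\beta'$, then any geodesic from $\beta'_{s'}$ to $\beta_s$, then $\beta$, gives a member.

Consequently, restrictions of fronts to subintervals are fronts, and triples of positions form networks. Time reversal and shrinking the $A_i$ also preserve fronts.

A front is *regular* if there are a continuous $P:\mathcal F\to(0,\infty)$ and a constant $\Lambda'$ such that $\beta_s=\beta'_{s'}$ implies
$$a(\beta)-a(\beta')\le P(\beta)(s'-s)+\Lambda'(s'-s)^2,\tag{6}$$
and also implies $P(\beta)=P(\beta')$ when $s=s'$.

**Lemma 4.** Consider a compact set of pairs $(p,\beta)$, with $p\in(Y,m_Y)$, whose sections are fronts of length $r$. Suppose a random pair has a bounded weight with $[w;(p,\beta_0)]\le m_Y\otimes m$. It can be rerouted, keeping the laws of $(p,\beta_0,w)$ and $(p,\beta_r)$, so that
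$$[e^{-C_0s}w;(p,\beta_s)]\le m_Y\otimes m\qquad(0\le s\le r/2),$$
where $C_0=C_0(K_0,N,r)$.

*Proof.* Let $s<s'\le r/2$. Apply Lemma 3 with $g(l)=\Lambda(l-r+s)_+$, and then the Fubini principle. The network at times $s,s',r$ expands by $M(u,v)=e^{-C_0(s'-s)}u$. Apply Lemma 1 from left to right along a grid, then refine the grid and take a weak limit. ∎

From now on $K_0=\nu\kappa$. The letter $c$ denotes positive constants that tend to $1$ as $\varepsilon\to0$.

**Proposition 5.** For a regular front of length $r<\pi_\kappa$, the network $(\beta_0,\beta_{tr},\beta_r)$ expands by
$$\sigma_\kappa^{1-t}(r)^\nu u\ \oplus_\nu\ \sigma_\kappa^t(r)^\nu v.$$

*Proof.* Since we may shrink the $A_i$, it suffices to bound $m(\mathcal F_{tr})$, given a random member with $[V_0;\beta_0]\le m$ and $[V_1;\beta_r]\le m$.

*Step 1.* We prove
$$m(\mathcal F_{r/2})\ge\chi(r)\,(V_0\oplus_\nu V_1),\qquad\chi(r)=2\,\sigma^{1/2}_{\nu\kappa/N}(r)^N.\tag{7}$$
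One dimension is gained by stretching intervals, as in [CMo1].

The subfronts $\{P\in I\}$, for disjoint compact intervals $I$, have disjoint midpoint sets. Conditioning on one multiplies both $V_i$ by its probability. So it suffices to prove (7) up to a factor $P_-/P_+$, assuming $0<P_-<P<P_+$.

Fix $u_0,u_1>0$ with $u_0+u_1=2$, and put
$$J_0=[0,u_0\varepsilon],\qquad J_1=[r-u_1\varepsilon,r],\qquad J=\tfrac12(J_0+J_1).$$
Fix $z$ and one of these three windows. On the times $s$ in that window with $z\in\mathcal F_s$, the level is a function of $s$. By (6), for small $\varepsilon$ its difference quotients have absolute value in $[P_-,P_+]$.

Apply Lemma 4 to both halves of the front, so that $[cV_i;\beta_s]\le m$ for $s\in J_i$. Put $s_0(\xi)=u_0\xi$ and $s_1(\xi)=r-u_1\varepsilon+u_1\xi$. Let $\xi$ be uniform on $[0,\varepsilon]$ and independent of $\beta$. Changing variables from $s$ to $a$ gives
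$$[cP_-\varepsilon u_iV_i;\,(a(\beta),\beta_{s_i(\xi)})]\le da\otimes m.$$

For each fixed level, the segments $\beta|_{[s_0(\xi),s_1(\xi)]}$ form a calibrated family. Indeed, on that level time is a 1-Lipschitz function of position, and
$$\tfrac12\big(s_1(\xi_1)-s_0(\xi_0)\big)^2-\tfrac12u_0u_1(\xi_1-\xi_0)^2$$
is a function of $\xi_1$ minus a function of $\xi_0$. These two functions are the potentials.

The segments have length $r+O(\varepsilon)$, and their midpoints occur at times in $J$. By (4) and the Fubini principle,
$$P_+\int_Jm(\mathcal F_s)\,ds\ \ge\ (da\otimes m)\{(a(\beta),\beta_s):\beta\in\mathcal F,\ s\in J\}\ \ge\ cP_-\varepsilon\,\frac{\chi(r)}2\,(u_0V_0\oplus_Nu_1V_1).$$
Divide by $|J|=\varepsilon$ and let $\varepsilon\to0$, using upper semicontinuity. The supremum of the last mean over $u_0+u_1=2$ is $2(V_0\oplus_\nu V_1)$. This proves (7).

*Step 2.* Let $h=r/k$. Consider vectors $(v_0,\dots,v_k)$, with $v_0=V_0$ and $v_k=V_1$, for which some random member satisfies $[v_i;\beta_{ih}]\le m$ for all $i$. They form a nonempty compact set. Choose one with maximal sum. Then
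$$v_i\ge\chi(2h)\,(v_{i-1}\oplus_\nu v_{i+1})\qquad(0<i<k).$$
Otherwise (7) and Lemma 1 would increase $v_i$. Here Lemma 1 is applied to the concave minorant $M(v_{i-1},v_{i+1})\min(u/v_{i-1},v/v_{i+1})$ of the mean $M$ in (7), omitting any quotient with zero denominator.

If $\nu=0$, then $\chi=1$, and $v_i\ge\max(V_0,V_1)$ for $0<i<k$.

If $\nu>0$, then $y_i=v_i^{1/\nu}$ satisfies $y_{i-1}+y_{i+1}\le\chi(2h)^{-1/\nu}y_i$, where
$$\chi(2h)^{-1/\nu}=2-\kappa h^2+O(h^4)=2\operatorname{sn}_{\kappa_h}'(h),\qquad\kappa_h\to\kappa.$$
Since $r<\pi_{\kappa_h}$ for small $h$, the discrete maximum principle gives
$$y_i\ge\sigma_{\kappa_h}^{1-i/k}(r)y_0+\sigma_{\kappa_h}^{i/k}(r)y_k.$$
In both cases, use $m(\mathcal F_{ih})\ge v_i$ and let $i/k\to t$. ∎

**Corollary 6.** If $N>1$, then $\operatorname{diam}F\le\pi_\kappa$.

*Proof.* Otherwise, take a closed ball $A_0$ at distance greater than $\pi_\kappa$ from a point $o$, and let $A_1$ be its closed $\pi_\kappa$-neighborhood. For $r<\pi_\kappa$, the functions $a_0=-\mathsf d(\cdot,o)$ and $a_1=-\mathsf d(\cdot,o)-r$ define a regular front with $P=1$. Proposition 5 gives $m(A_1)\ge\sigma_\kappa^{1/2}(r)^\nu m(A_0)$, which diverges as $r\to\pi_\kappa$. ∎

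## 5. Geodesics in the warped product

Let $B,f,K,\kappa$ be as in Theorem A. **We also allow $B$ to be a point**, with $d=0$, $f=1$ and $K=\kappa$. Assume only that $F$ satisfies $\mathrm{BM}(\nu\kappa,N)$ and has diameter at most $\pi_\kappa$. Put
$$C=B\times_f^NF,\qquad n=N+d,\qquad T_k^t=t\,\sigma_K^t(L)^{k-1}.$$
We have $f>0$ off $\partial B$. If $\partial B\ne\emptyset$, then $\kappa>0$ (see [AB, K1]), so $F$ is compact. Thus $C$ is a space in our sense.

We use two published results.

**(I)** For every finite-dimensional Alexandrov space $Y$ of curvature $\ge\kappa$, the space $B\times_fY$ has curvature $\ge K$ [AB, Theorem 1.2]. Closed intervals of length at most $\pi_\kappa$ are allowed as $Y$.

**(II)** A $k$-dimensional Alexandrov space of curvature $\ge K$, with the measure $\mathcal H^k$, is non-branching and satisfies $\mathrm{CD}((k-1)K,k)$ [P, ZZ]. Consequently, for every compactly supported optimal dynamical plan with an initial density $\rho_0$, there are densities $\rho_t$ for $t<1$, and almost surely
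$$\rho_t(\gamma_t)^{-1}\ge T_k^{1-t}\rho_0(\gamma_0)^{-1}\oplus_kT_k^t\rho_1(\gamma_1)^{-1}.\tag{8}$$
The last term is dropped if there is no final density. See [S, CMo2] and [CM, §§6, 9]. The case $k=1$ is elementary.

### Shadows

Let $\hat B=B\times_f\mathbb R$, with the measure $\hat m=f\mathcal H^d\otimes d\theta$. By (I), every strip $B\times_fI$ with $|I|\le\pi_\kappa$ is an Alexandrov space. Its Hausdorff measure is $\hat m$, as almost isometric charts at regular points of $B$ show. In particular, geodesics of $\hat B$ do not branch where $f>0$.

Let $D(p,p',\ell)$ be the distance from $(p,0)$ to $(p',\ell)$ in $\hat B$. It is nondecreasing in $\ell\ge0$. Replacing fiber components by geodesics gives
$$\mathsf d_C((p,x),(p',y))=D(p,p',\mathsf d(x,y)).$$

Suppose $f(p),f(p')>0$ and $\ell<\pi_\kappa$. Then $D(p,p',\ell)<\mathsf d(p,o)+\mathsf d(o,p')$ for every zero $o$ of $f$. Otherwise the horizontal paths through $o$ to the points $(p',\ell')$, $\ell\le\ell'<\pi_\kappa$, would be branching geodesics in a strip.

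So the corresponding geodesics of $\hat B$ and $C$ avoid the zeros of $f$. Scaling $\theta$ down then shows that $D(p,p',\cdot)$ is strictly increasing up to $\pi_\kappa$.

A *shadow* is a geodesic $\hat\gamma=(\alpha,\theta):[0,1]\to\hat B$ with $f(\alpha)>0$, $\theta_0=0$ and $\theta_1=\ell\in[0,\pi_\kappa)$. The geodesics of $C$ just described are exactly the curves
$$\gamma_t=(\alpha_t,\beta_{\theta_t}),$$
where $\hat\gamma$ is a shadow and $\beta:[0,\ell]\to F$ is a unit-speed geodesic. Minimizing the energy in $\theta$ gives Clairaut's relation
$$f(\alpha)^2\dot\theta=P:=\ell\Big/\int_0^1f(\alpha)^{-2}.$$
Strict monotonicity of $D$ and the diameter bound for strips give $L<\pi_K$.

For a shadow with $\ell>0$,
$$f(\alpha_t)\frac{\operatorname{sn}_\kappa\theta_t}{\operatorname{sn}_\kappa\ell}\ge\sigma_K^t(L)f(\alpha_1),\qquad f(\alpha_t)\frac{\operatorname{sn}_\kappa(\ell-\theta_t)}{\operatorname{sn}_\kappa\ell}\ge\sigma_K^{1-t}(L)f(\alpha_0).\tag{9}$$
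To prove this, take $Y$ in (I) to be the model surface of curvature $\kappa$. Lift the shadow along two geodesics of $Y$ that leave one point at angle $\eta$. At time $t$, the lifts are at distance $\eta f(\alpha_t)\operatorname{sn}_\kappa\theta_t+o(\eta)$. Monotonicity of comparison angles shows that $f(\alpha_t)\operatorname{sn}_\kappa\theta_t/\operatorname{sn}_K(tL)$ is nonincreasing. This gives the first inequality, and time reversal gives the second.

*Almost every geodesic of an optimal plan between absolutely continuous measures on $C$ has a shadow.* We only need to exclude fiber distance $\pi_\kappa$. Suppose $((p,x),(p_1,y))$ and $((p,x'),(p_1',y'))$ lie in the support of the coupling, have $f>0$ at their ends, and have fiber distance $\pi_\kappa$. Cyclical monotonicity and strict monotonicity of $D$ force $\mathsf d(x',y)=\pi_\kappa$. So, for each $p$, the exceptional starting points lie on one sphere, which is null by Lemma 3.

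### States

Fix a calibrated family in $C$, with potentials $\phi_i$, and a compact set $\Sigma$ of shadows. Let $G$ be the compact set of members whose shadow lies in $\Sigma$.

Let $\gamma',\gamma\in G$. Let $\omega:[0,1]\to\hat B$ run from $(\alpha'_0,\vartheta_0)$ to $(\alpha_1,\vartheta_1)$, where $\vartheta_1-\vartheta_0\ge\mathsf d(\beta'_0,\beta_\ell)$. Then
$$\phi_1(\gamma_1)-\phi_0(\gamma'_0)\le\tfrac12D\big(\alpha'_0,\alpha_1,\mathsf d(\beta'_0,\beta_\ell)\big)^2\le\tfrac12\int_0^1|\dot\omega|^2.\tag{10}$$
If the outer terms are equal, $\omega$ is a geodesic.

The *state* of $\gamma$ at $r\in[0,\ell]$ is $\zeta=(\hat\gamma,\phi_0(\gamma_0),r,\beta_r)$. Let $\mathcal S$ be the compact set of states. Write $\hat\gamma-r$ for $(\alpha,\theta-r)$, and define
$$\Phi_t(\zeta)=(\hat\gamma_t-r,\ \beta_r)\in\hat B\times F,\qquad\bar m=\hat m\otimes m_F=f^{-\nu}m_C\otimes d\theta.$$

*The map $\Phi_t$ is injective for $0<t<1$.* Suppose two states have the same image. Splice $\hat\gamma-r$ and $\hat\gamma'-r'$ at time $t$, in both orders. Both curves are admissible in (10), because $\beta_r=\beta'_{r'}$. The sum of the two inequalities is an equality, so both curves are geodesics. Non-branching gives $\hat\gamma-r=\hat\gamma'-r'$, hence $r=r'$ and $\hat\gamma=\hat\gamma'$. Equality in (10) then gives $\phi_0(\gamma_0)=\phi_0(\gamma_0')$.

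Taking $r=\theta_t$, we see in particular that $\gamma_t$ determines the shadow.

Define measures on $\mathcal S$ by $\lambda_t(A)=\bar m(\Phi_tA)$, for $0<t<1$. For fixed $z=\beta_r$, (10) shows that the endpoint pairs of the curves $\hat\gamma-r$ are cyclically monotone. Locally in $\mathcal S$, these curves lie in one strip. We can therefore apply (II), with $k=d+1$, for each $z$ and integrate. This gives three facts.

**(J1)** If $[w;\Phi_0\zeta]\le\bar m$, then $[T_{d+1}^{1-t}w;\zeta]\le\lambda_t$. The time-reversed statement holds for $\Phi_1$.

**(J2)** Any two $\lambda_t$ are equivalent, with density bounded above and away from zero. This follows from the one-sided form of (8) on subintervals.

**(J3)** Put $j_t=d\lambda_t/d\lambda_\varepsilon$. For fixed $t$ and small $\varepsilon$, (8) on $[\varepsilon,1-\varepsilon]$ gives
$$j_t\ge c\,\big(T_{d+1}^{1-t}\oplus_{d+1}T_{d+1}^t\,j_{1-\varepsilon}\big)\qquad\lambda_\varepsilon\text{-a.e.}$$

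The next lemma takes the place of the third-order estimate of [CM].

**Lemma 7 (monotonicity).** Let $\zeta^-,\zeta^+$ be states of one random geodesic, at positions with constant difference $r^+-r^-=\Delta>0$. Suppose both laws are absolutely continuous with respect to $\lambda_\varepsilon$. Then $j_t(\zeta^-)\ge j_t(\zeta^+)$ almost surely, for $\varepsilon<t<1$.

*Proof.* Otherwise, condition on an event where $j_t(\zeta^-)<j_t(\zeta^+)$ and both densities are bounded. Write
$$\Phi_\varepsilon\zeta^-=(u,z^-),\qquad\Phi_t\zeta^+=(v-\Delta,z^+).$$
Apply Lemma 2 to $(u,z^-)$ and $(v,z^+)$. The new variables again determine states $\zeta^\pm$, with unchanged laws, and $\mathsf d(z^-,z^+)=\Delta$ still holds. Choose $\gamma^\pm\in G$ representing these states.

Let $\omega$ follow $\hat\gamma^--r^-$ on $[0,\varepsilon]$, a geodesic from $u$ to $v$ on $[\varepsilon,t]$, and $\hat\gamma^+-r^++\Delta$ on $[t,1]$. Its $\theta$-increment is $r^-+\Delta+\ell^+-r^+$, so it is admissible in (10).

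The defect in (10) is a sum of functions of $\zeta^-$, of $(u,v)$, and of $\zeta^+$. Its expectation is therefore unchanged, and it was zero before. So $\omega$ is almost surely a geodesic. Non-branching gives
$$\omega=\hat\gamma^--r^-=\hat\gamma^+-r^++\Delta.$$
Hence $(v,z^-)=\Phi_t\zeta^-$ and $(u-\Delta,z^+)=\Phi_\varepsilon\zeta^+$. Since $\bar m$ is invariant under translation in $\theta$, Lemma 2 reads
$$\mathrm{Ent}(\zeta^-|\lambda_t)+\mathrm{Ent}(\zeta^+|\lambda_\varepsilon)\le\mathrm{Ent}(\zeta^-|\lambda_\varepsilon)+\mathrm{Ent}(\zeta^+|\lambda_t).$$
This says $\mathbb E\log j_t(\zeta^-)\ge\mathbb E\log j_t(\zeta^+)$, a contradiction. ∎

**Lemma 8.** Suppose $\ell>0$ on $\Sigma$. Fix $t\in[0,1)$, $p\in B$ and a compact interval $J$. Consider those $\gamma\in G$ with $\alpha_t=p$ and $\theta_t+J\subset[0,\ell]$. Their curves $J\ni s\mapsto\beta_{\theta_t+s}$ form a front, which is regular if $t>0$. Switching between two such curves gives a member of $G$, with the shadow of the second.

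*Proof.* Define the level by $a=\phi_0(\gamma_0)+tL^2/2$, and put $r_+=\ell-\theta_t$. For two such geodesics and $\delta\ge-r_+$,
$$\mathsf d(\beta'_{\theta'_t+s'},\beta_{\theta_t+s})\le s-s'+\delta\quad\Longrightarrow\quad a-a'\le P\delta+\frac{P\delta^2}{2r_+}.\tag{11}$$
To see this, use (10) with $\omega=\hat\gamma'-\theta'_t$ on $[0,t]$ and $\omega=(\alpha,(1+\delta/r_+)(\theta-\theta_t))$ on $[t,1]$. The energy is computed from $\int_t^1f^2\dot\theta^2=Pr_+$.

By compactness, $P$ and $r_+$ are bounded above and away from zero. Thus (11) shows that the level is a well-defined continuous function of the position at each fixed $s$. It also gives the defining inequality of a front, and (6).

Suppose now that $a=a'$ and that the hypothesis of (11) holds with $\delta=0$. Then equality holds in (10). Non-branching gives $\omega=\hat\gamma-\theta_t$. Hence $\theta'_t=\theta_t$, and $\hat\gamma'=\hat\gamma$ if $t>0$. Strict monotonicity of $D$ gives $\mathsf d(\beta'_0,\beta_\ell)=\ell$.

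So following $\beta'$, then any connecting geodesic, then $\beta$, gives a member of $G$ with shadow $\hat\gamma$. Our curves therefore make up the entire front. If $t>0$, members meeting at the same time have the same shadow, hence the same $P$. ∎

## 6. The main estimate

**Proposition 9.** Suppose $\Sigma$ is the union of a compact set on which $\ell=0$ and a compact set on which $\ell>0$. Let $\gamma\in G$ be random. Let $w_i=w_i(\gamma_i)$ be bounded and positive, with $[w_i;\gamma_i]\le m_C$. Keeping the laws of $\gamma_0$ and $\gamma_1$, we can arrange either of the following.

**(a)** If $N\ge2$ and $\mathcal T\subset(0,1)$ is finite, there are bounded weights $\tilde w_t$, $t\in\mathcal T$, such that
$$[T_n^{1-t}\tilde w_t\oplus_nT_n^tw_1;\gamma_t]\le m_C,\qquad\mathbb E\,\psi(L,\tilde w_t^{1/\nu})\ge\mathbb E\,\psi(L,w_0^{1/\nu})$$
for every continuous $\psi$ that is concave in its second argument.

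**(b)** For any $N\ge1$ and any fixed $t,q\in(0,1)$,
$$[T_n^{1-t}w_0\odot_nT_n^tw_1;\gamma_t]\le m_C.$$

*Proof.* Since $\gamma_t$ determines the shadow, we can treat the two parts of $\Sigma$ separately.

Suppose $\ell=0$. Condition on the constant fiber coordinate and apply (8) in $B$. Multiply by
$$f(\alpha_t)^N\ge(\sigma_K^{1-t}f(\alpha_0))^N\oplus_N(\sigma_K^tf(\alpha_1))^N$$
and use (3). This gives (8) in $C$ with $k=n$. If $B$ is a point, the geodesics are constant and (8) is trivial. Since $w_i\le1/\rho_i(\gamma_i)$, both assertions follow, with $\tilde w_t=w_0$.

Now suppose $\ell>0$ on $\Sigma$. In case (b), put $\mathcal T=\{t\}$. The constants $c$ below are uniform on $\Sigma$.

*Step 1: the ends.* Apply Lemma 4 to the fronts of Lemma 8 with $t=0$ and $J=[0,\frac13\min_\Sigma\ell]$, using $p=\alpha_0$ as the parameter. Do the same at the other end. For all small $r\ge0$ we then have
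$$[e^{-C_0r}w_0;(\alpha_0,\beta_r)]\le m_C,\qquad[e^{-C_0r}w_1;(\alpha_1,\beta_{\ell-r})]\le m_C.\tag{12}$$

*Step 2: passage to states.* Partition $\Sigma$ into finitely many Borel pieces on which $\ell$ and each $\theta_t$, $t\in\mathcal T$, vary by at most $\varepsilon^2$. Work on the event that the shadow lies in one piece. Choose a reference shadow in that piece, and put
$$b_0=0,\qquad b_t=\theta_t^{\rm ref}\ \ (t\in\mathcal T),\qquad b_1=\ell^{\rm ref}-2\varepsilon.$$
For small $\varepsilon$, these numbers increase strictly with the index.

Let $\xi$ be uniform on $[0,\varepsilon]$ and independent of $\gamma$. Let $\zeta_t$ be the state of $\gamma$ at $b_t+\xi$. Given $\gamma$, the $\theta$-coordinates of $\Phi_0\zeta_0$ and $\Phi_1\zeta_1$ have density at most $1/\varepsilon$ and size at most $3\varepsilon$. So (12) gives
$$[c\varepsilon w_if(\alpha_i)^{-\nu};\Phi_i\zeta_i]\le\bar m\qquad(i=0,1).$$
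Apply (J1) at times $\varepsilon$ and $1-\varepsilon$. We get $[v_i;\zeta_i]\le\lambda_\varepsilon$ for the bounded positive weights
$$v_0=\frac{c\varepsilon w_0}{f(\alpha_0)^\nu},\qquad v_1=\frac{c\varepsilon w_1}{f(\alpha_1)^\nu\,j_{1-\varepsilon}(\zeta_1)}.$$

*Step 3: fiber motion.* For $t<t'$, consider the triples of states at positions $\xi$, $b_t+\xi$, $b_{t'}+\xi$ along one geodesic. Here $\xi\in[0,\varepsilon]$, and the shadow ranges over the closure of the piece. These triples form a network.

View this network through $\Phi_\varepsilon$, with the parameter $(p,\vartheta)=(\alpha_\varepsilon,\theta_\varepsilon-\xi)$. The three $\hat B$-coordinates are fixed translates of this parameter. The three fiber positions are $\beta_{\theta_\varepsilon+b-\vartheta}$, for $b=0,b_t,b_{t'}$.

Each section comes from a regular front: apply Lemma 8 to the compact set of shadows with $\theta_\varepsilon-\vartheta\in[0,\varepsilon]$. By the Fubini principle, the network expands with respect to $\lambda_\varepsilon$ by the mean in Proposition 5.

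In case (a) this mean is concave, since $\nu\ge1$. Go through $\mathcal T$ in decreasing order. If $t'$ was the last time treated, starting with $t'=1$, apply Lemma 1 to $(\zeta_0,\zeta_t,\zeta_{t'})$. It gives $[v_t;\zeta_t]\le\lambda_\varepsilon$, where
$$v_t^{1/\nu}=\frac{\operatorname{sn}_\kappa(b_{t'}-b_t)}{\operatorname{sn}_\kappa b_{t'}}\,v_0^{1/\nu}+\frac{\operatorname{sn}_\kappa b_t}{\operatorname{sn}_\kappa b_{t'}}\,v_{t'}^{1/\nu}.$$
In later steps, $v_t$ stays attached to the part of the geodesic from $\zeta_t$ onward, while the initial part is resampled. All the states of a geodesic share its shadow.

Put $S_t^-=\operatorname{sn}_\kappa(b_1-b_t)/\operatorname{sn}_\kappa b_1$ and $S_t^+=\operatorname{sn}_\kappa b_t/\operatorname{sn}_\kappa b_1$. Both satisfy the same linear recursion. Unwinding it therefore gives
$$v_t=c\varepsilon\left[\Big(\frac{S_t^-}{f(\alpha_0)}\Big)^\nu\tilde w_t\ \oplus_\nu\ \Big(\frac{S_t^+}{f(\alpha_1)}\Big)^\nu\frac{w_1}{j_{1-\varepsilon}(\zeta_1)}\right].\tag{13}$$
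Here $\tilde w_t^{1/\nu}$ is a convex combination, with constant coefficients, of the values taken by $w_0^{1/\nu}$ at the successive steps. Each of these values has the same joint law with the shadow as $w_0^{1/\nu}$. This proves the assertion about $\psi$.

In case (b), apply Lemma 1 once, with $\odot_\nu$. We obtain (13) with $\odot_\nu$ and $\tilde w_t=w_0$. For the rest of case (b), read $\odot$ for $\oplus$.

*Step 4: base motion.* We have $[v_tj_t(\zeta_t);\zeta_t]\le\lambda_t$. The weights are positive, so $\zeta_t$ and $\zeta_1$ have absolutely continuous laws. Lemma 7 and (J3) give
$$j_t(\zeta_t)\ge j_t(\zeta_1)\ge c\,\big(T_{d+1}^{1-t}\oplus_{d+1}T_{d+1}^t\,j_{1-\varepsilon}(\zeta_1)\big).$$
Multiply by (13) and apply (3). The factor $j_{1-\varepsilon}(\zeta_1)$ cancels, and $\nu+d+1=n$. Using (9), we obtain
$$v_tj_t(\zeta_t)\ge c\varepsilon f(\alpha_t)^{-\nu}W_t,\qquad W_t:=T_n^{1-t}\tilde w_t\oplus_nT_n^tw_1.$$

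Different pieces use disjoint sets of states, so their bounds combine. Pushing forward by $\Phi_t$ gives
$$[c\varepsilon W_t;\Phi_t\zeta_t]\le m_C\otimes d\theta.$$
The $\theta$-coordinate of $\Phi_t\zeta_t$ lies in $[-\varepsilon-\varepsilon^2,\varepsilon^2]$. Integrating it out gives
$$[cW_t;(\alpha_t,\beta_{b_t+\xi})]\le m_C.$$
This point is within $O(\varepsilon)$ of $\gamma_t$. Take a weak limit, as $\varepsilon\to0$, of the joint laws of $\gamma$ and the bounded weights $w_0,w_1,\tilde w_t$. The laws of $(\gamma_i,w_i)$ are fixed throughout, and all the assertions pass to the limit. ∎

## 7. Proofs of Theorems A and B

Keep the assumptions of §5, and put $K_1=(n-1)K$. Then $T_n^t=(\tau^t_{K_1,n})^n$.

**Claim 1. The space $C$ satisfies $\mathrm{BM}(K_1,n)$.**

Take a calibrated family and a random member as in (4). With probability at least $1-\delta$, its shadow lies in a set $\Sigma$ as in Proposition 9. Apply part (b) on this event, with $w_i=V_i$, and compare total masses. Let $\delta\to0$, maximize over $q$, and use $\tau\ge\sigma$. This gives (4).

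**Claim 2. If $N\ge2$, then $C$ satisfies $\mathrm{CD}(K_1,n)$.**

Let $\mu_i=\rho_im_C$ have finite second moments. The optimal dynamical plans between them form a compact set. For such a plan, let $\rho_t$ be the density of the absolutely continuous part of the law of $\gamma_t$. For $t\in(0,1)$, $N'\ge n$ and $k,\eta>0$, consider the inequality
$$\int\big(\rho_t^{-1/N'}\wedge2k\big)\rho_t\,dm_C\ \ge\ \mathbb E\Big[\big(\tau^{1-t}_{K_1,N'}\rho_0(\gamma_0)^{-1/N'}\big)\wedge k+\big(\tau^t_{K_1,N'}\rho_1(\gamma_1)^{-1/N'}\big)\wedge k\Big]-\eta.\tag{14}$$

This defines a closed set of plans. The left side is upper semicontinuous, because its integrand is concave in $\rho_t$, sublinear at infinity, and at most $2k\rho_t$. The right side is continuous by Lusin's theorem, since the endpoint laws are fixed and the integrand is bounded.

We show that any finitely many inequalities (14) can be satisfied together. Start with any optimal plan. Choose a compact set of geodesics, of probability at least $1-\delta$, whose shadows lie in a set $\Sigma$ as in Proposition 9. The restricted plan lives on a calibrated family. Apply part (a) to it, with
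$$w_i=\rho_i(\gamma_i)^{-1}\wedge\delta^{-1}.$$
Leave the remaining mass unchanged, and put $W_t=0$ there. The resulting plan is optimal, and $[W_t;\gamma_t]\le m_C$.

By conditional Jensen, the left side of (14) is at least $\mathbb E[W_t^{1/N'}\wedge2k]$. Multiply $W_t$ by $(1-t)^{N'-n}\oplus_{N'-n}t^{N'-n}=1$. Then (3) and (2) give, on the rerouted part,
$$W_t^{1/N'}\ge\tau^{1-t}_{K_1,N'}\tilde w_t^{1/N'}+\tau^t_{K_1,N'}w_1^{1/N'}.$$
Use Proposition 9(a) with $\psi(L,u)=(\tau^{1-t}_{K_1,N'}(L)u^{\nu/N'})\wedge k$ to replace $\tilde w_t$ by $w_0$. This yields (14) with an error of at most
$$2k\delta+k\mu_0(\rho_0<\delta)+k\mu_1(\rho_1<\delta),$$
which tends to zero with $\delta$.

By compactness, one plan satisfies all the inequalities (14), and hence satisfies them with $\eta=0$. Taking $k=1$ and $N'\to\infty$ shows that $\int\rho_t\,dm_C=1$. Letting $k\to\infty$ gives (1). This proves Claim 2.

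**Proof of Theorem B.** The space satisfies $\mathrm{BM}(K,N)$. Take it as the fiber, with $B$ a point and $\kappa=K/(N-1)$. Corollary 6 supplies the diameter bound, and Claim 2 applies. We have in fact shown
$$\mathrm{BM}(K,N)\Longrightarrow\mathrm{CD}(K,N)\qquad(N\ge2).\tag{15}$$
∎

**Proof of Theorem A.** Claim 1 gives $\mathrm{BM}((n-1)K,n)$. Since $n=N+d\ge2$, (15) applies. ∎

## 8. Proof of Theorem C

**Lemma 10.** In a BM space, (4) also holds for $G\cap\{L\in I\}$, where $G$ is calibrated, $I$ is a compact interval, and $V_i\ge0$.

*Proof.* We claim that for almost every $x\in G_0$, all members of $G$ starting at $x$ have the same length. Otherwise, a countable covering by small balls gives compact sets $A,A',A''$ such that $m(A)>0$, every point of $A$ is joined in $G$ to both $A'$ and $A''$, and
$$\max_{A\times A'}\mathsf d<\min_{A\times A''}\mathsf d.$$
The two subfamilies have disjoint positions at each interior time. By Lemma 3, each occupies measure at least $(1-o(1))m(A)$ as $t\to0$. Both lie in shrinking neighborhoods of $A$, which is impossible.

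If $V_0>0$, restrict the starting points to a compact set of almost full probability on which the length is unique and lies in $I$. Then apply (4). If only $V_1>0$, reverse time. ∎

Let $X$ and $Y$ be the two factors. By (15), it suffices to prove $\mathrm{BM}(K,N_1+N_2)$ for $X\times Y$. Take $G,t,V_0,V_1$ as in (4), and write $\gamma_s=(x_s,y_s)$.

The point $\gamma_t$ determines the lengths $L_1,L_2$ of the two components, because switching at time $t$ gives a geodesic. As in Proposition 5, we may therefore estimate separately the families
$$G'=G\cap\{L_1\in I_1,\ L_2\in I_2\},$$
with arbitrarily short compact intervals $I_i$, and add the results.

Fix $q\in(0,1)$, and define $k_i$ by
$$k_iu^qv^{1-q}=u\inf_{I_i}(\sigma^{1-t}_{K/N_i})^{N_i}\ \odot_{N_i}\ v\inf_{I_i}(\sigma^t_{K/N_i})^{N_i}.$$
These constants are finite by the Bonnet–Myers bound [S].

Write $H_{ss'}=\mathrm{Ent}(x_s,y_{s'})$. Among random members of $G'$ with the given endpoint laws, choose one minimizing $H_{10}$. Call the minimum $H$. It is finite by Lemma 2, which preserves the cost and the laws of both lengths.

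For fixed $y_0$, the $X$-components of $G'$ are exactly the members with length in $I_1$ of a calibrated family. Its potentials are $\phi_0(\cdot,y_0)$ and
$$x_1\mapsto\min_x\{\phi_0(x,y_0)+\mathsf d(x,x_1)^2/2\},$$
the latter restricted to the endpoints that occur. By Lemma 10 and the Fubini principle, the network $((x_0,y_0),(x_t,y_0),(x_1,y_0))$ expands by $k_1u^qv^{1-q}$. Likewise, the network $((x_1,y_0),(x_1,y_t),(x_1,y_1))$ expands by $k_2u^qv^{1-q}$.

Apply Lemma 1 to both networks, with truncated reciprocal densities as weights, and glue along $(x_1,y_0)$. For positive $W$, the bound $[W;z]\le m$ implies $\mathrm{Ent}(z)\le-\mathbb E\log W$. So for every $\eta>0$ we obtain a random member of $G'$ with
$$H_{t0}\le qH_{00}+(1-q)H-\log k_1+\eta,\qquad H_{1t}\le qH+(1-q)H_{11}-\log k_2+\eta.$$

Now apply Lemma 2 to $(x_t,y_0)$ and $(x_1,y_t)$. Reattach $x_0$ given the first pair and $y_1$ given the second. The laws of $(x_0,x_t)$, $(x_t,x_1)$, $(y_0,y_t)$ and $(y_t,y_1)$ are unchanged. Hence the expected energy of the broken geodesic through $(x_t,y_t)$ is unchanged, and this curve again belongs almost surely to $G'$.

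Its new value of $H_{10}$ is at least $H$, by minimality. Lemma 2 and the two bounds above therefore give
$$H_{tt}\le qH_{00}+(1-q)H_{11}-\log(k_1k_2)+2\eta.$$
Since $m(G'_t)\ge e^{-H_{tt}}$ and $H_{ii}\le-\log V_i$, we conclude that
$$m(G'_t)\ge k_1k_2V_0^qV_1^{1-q}.$$
Add these bounds over the subfamilies, shrink the intervals, apply (2), and maximize over $q$. This is (4) with dimension $N_1+N_2$. ∎
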